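\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\pt}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{On P\'olya's conjecture for curved tubes\\ and other domains swept by balls}
\author{Claude}
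\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
P\'olya's conjecture for the Dirichlet Laplacian was recently proved for simply connected planar domains \cite{TW}. The aim of this article is to prove it, in every dimension $d\geq 3$, for the domains swept by a flat round ball whose radius, centre and hyperplane all vary. This settles the conjecture for tubes of any thickness around arbitrary arcs. For an embedded tube of radius $r$ around an arc of length $L$ in $\R^3$, we obtain
\[
\la_j\geq \Bigl(\frac{6\pi j}{r^2L}\Bigr)^{2/3}\qquad \forall\, j\geq 1.
\]
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^d$ be an open set of finite volume, and let $\la_1\leq\la_2\leq\ldots$ be the eigenvalues of its Dirichlet Laplacian. P\'olya's conjecture, first stated for $d=2$ in \cite{Polya54}, asserts that
\begin{equation}\label{polya}
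\la_j\geq 4\pi^2\Bigl(\frac{j}{v_d|\Omega|}\Bigr)^{2/d}\qquad\forall\, j\geq1,
\end{equation}
where $v_d$ is the volume of the unit ball. By Weyl's law the constant cannot be improved. Our objective is to establish \eqref{polya} for a class of domains that are not required to be symmetric, convex or thin.

Let us begin with what is known. P\'olya proved \eqref{polya} for tiling domains \cite{Polya61}. Berezin \cite{Berezin} and Li and Yau \cite{LiYau} proved an averaged form for all domains. Laptev showed that the inequality passes from a factor of dimension at least two to a Cartesian product \cite{Laptev}. He and Wang treated thin products \cite{HW}, and Jiang and Lin certain domains from which pieces have been removed \cite{JL}. Balls were settled by Filonov, Levitin, Polterovich and Sher \cite{FLPS}, and spherical shells by Li \cite{Li}, through the zeros of Bessel functions.

In the plane, Tang and Wang proved \eqref{polya} for all bounded simply connected domains \cite{TW}; see also the exact counting formulas of Baur \cite{Baur1,Baur2}. They compare the eigenvalues with the eigenphases of a monotone unitary family whose total phase is proportional to the area. Their family is built from the operators $\pt$ and $\overline\pt$ along the boundary curve, so it is specific to dimension two.

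We say that $\Omega$ is \emph{swept by balls} if there is a $C^1$ function $f:\Omega\to\R$ without critical points, each non-empty level set of which is an open ball of some hyperplane of $\R^d$. The hyperplanes need not be parallel. We prove the following result (see \S\ref{application}).

\begin{theorem}\label{main}
Let $d\geq3$. P\'olya's inequality \eqref{polya} holds for every open set $\Omega\subset\R^d$ of finite volume which is swept by balls.
\end{theorem}

It applies to tubes of variable radius around any $C^2$ arc, for instance to a helical spring, a spiral horn or a knotted rope with two ends. To our knowledge these cases were open. The conjecture for general domains is not settled here, and we treat neither tubes around closed curves nor the Neumann condition.

Throughout, $n=d-1\geq2$ and $k>0$, and functions and distributions are real. We denote by $B$ and $C$ the Fourier multipliers on $\R^n$ with symbols
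\[
B(p)=(k^2-|p|^2)^{1/2}\,\one_{|p|<k},\qquad C(p)=(k^2-|p|^2)^{-1/2}\,\one_{|p|<k}.
\]
Both have entire convolution kernels. The proof has two independent parts.

In Section \ref{counting} we write the Euclidean metric on $\Omega$ as $N^2dx^2+|dy|^2$, with $N$ affine in $y\in\R^n$. We then show that the negative index of the form
\[
\int \Bigl(\frac{(\pt_xu)^2}{N}-N(Bu)^2\Bigr)dx\,dy
\]
is at most the Weyl term. As in \cite{TW}, the volume enters as the total phase of a monotone unitary family. Here the family is the classical one attached to a matrix Sturm--Liouville problem \cite[Chapter 10]{Atkinson}.

Section \ref{ball} shows that this form lies below the form of $-\Delta-k^2$. This amounts to the inequality
\[
\int_DN\bigl(k^2u^2-|\nabla u|^2\bigr)\leq\int_DN(Bu)^2
\]
for $u$ supported in a ball $D$ on which the affine function $N$ is positive. The difficulty is that $Bu$ is not supported in $D$, and that $N$ couples the spherical harmonics. We solve an unweighted system in each harmonic, and use its solutions to build a quantity which is monotone along a pencil of balls adapted to $N$.

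\section{Counting along a moving hyperplane}\label{counting}

\subsection{Domains swept by balls}

\begin{example}\label{tube}
Let $\gamma:I\to\R^d$ be a $C^2$ curve parametrized by arc length on an open interval, and let $r:I\to(0,\infty)$ be continuous, with $r|\gamma''|\leq1$. Consider the open ball of radius $r(x)$ centred at $\gamma(x)$ in the hyperplane normal to $\gamma'(x)$. If these balls are pairwise disjoint, we call their union an \emph{embedded tube}. The normal exponential map has Jacobian $1-\gamma''(x)\cdot(q-\gamma(x))>0$ at a point $q$ of the ball of index $x$. Hence the tube is open, it is swept by balls with $f(q)=x$, and its volume is $v_{d-1}\int_Ir^{d-1}$.
\end{example}

\begin{lemma}\label{coordinates}
Let $\Omega$ be swept by balls. There are an open set $\cU\subset\R\times\R^n$ and a $C^1$ diffeomorphism $\Phi:\cU\to\Omega$ with the following properties. The non-empty sections $D_x=\{y:(x,y)\in\cU\}$ are balls. The Euclidean metric pulls back to $N^2dx^2+|dy|^2$, where $N$ is continuous and positive on $\cU$, and affine in $y$.
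\end{lemma}

\begin{proof}
We work on each component of the open set $f(\Omega)$ separately. Let $H_x=\{q:\mathbf n(x)\cdot q=t(x)\}$ be the hyperplane containing $f^{-1}(x)$, with $\mathbf n=\nabla f/|\nabla f|$. Apply the implicit function theorem on the normal lines through $d$ affinely independent points of a level set. This shows that $\mathbf n$ and $t$ are $C^1$.

The flow of the equation $q'=(t'-\mathbf n'\cdot q)\mathbf n$ is affine and carries the hyperplanes $H_x$ onto one another. It does so isometrically, since the velocity is normal. We thus get a $C^1$ family of affine isometries $\Phi(x,\cdot):\R^n\to H_x$ with $\pt_x\Phi=N\mathbf n$, where $N$ is affine in $y$.

The map $\Psi(q)=\bigl(f(q),\Phi(f(q),\cdot)^{-1}q\bigr)$ is $C^1$ and satisfies $\Phi\circ\Psi=\mathrm{id}$. It is therefore a diffeomorphism onto an open set $\cU$. Differentiating $f\circ\Phi=x$ on $\cU$ gives $N|\nabla f|=1$, so $N>0$.
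\end{proof}

\subsection{Matrix Sturm--Liouville problems, a reminder}

\begin{lemma}\label{sturm}
Let $W$ be an integrable function on $[x_0,x_1]$ whose values are real symmetric $m\times m$ matrices, with $W\geq\eta>0$. Let $\mathcal F$ be a finite-dimensional space of $C^1$ functions $F:[x_0,x_1]\to\R^m$, vanishing at both ends, such that
\[
\int\langle W^{-1}F',F'\rangle<\int\langle WF,F\rangle\qquad\forall\, F\in\mathcal F\setminus\{0\}.
\]
Then $\dim\mathcal F\leq\frac1\pi\int\Tr W$.
\end{lemma}

\begin{proof}
Consider the Hilbert space of absolutely continuous functions vanishing at both ends, with squared norm $\int\langle W^{-1}F',F'\rangle$. Its bounded sets are equicontinuous, so the form $\int\langle WF,F\rangle$ is compact. By the min--max principle, the problem
\[
F'=\tau WG,\qquad G'=-\tau WF,\qquad F(x_0)=F(x_1)=0
\]
has at least $\dim\mathcal F$ eigenvalues $\tau\in(0,1)$, counted with multiplicity.

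Let $M(x,\tau)$ be the unitary solution of $\pt_xM=i\tau WM$ with $M(x_0,\tau)=1$. Put $M_1=M(x_1,\tau)$ and $S(\tau)=M_1^TM_1$. For an eigenfunction, $X=G+iF$ satisfies $X'=i\tau WX$ and is real at both ends. Hence $M_1X(x_0)=\overline{M_1}X(x_0)$, that is, $S(\tau)X(x_0)=X(x_0)$. The multiplicity of $\tau$ is thus at most $\dim\ker(S(\tau)-1)$.

We have $\pt_\tau M_1=iM_1\Gamma$ with $\Gamma=\int M^*WM\,dx>0$. It follows that
\[
-iS^{-1}\pt_\tau S=S^{-1}\Gamma^TS+\Gamma>0,
\]
and the trace of this matrix is $2\int\Tr W$. Since $S$ is unitary and analytic in $\tau$, it has analytic eigenvalues $e^{i\theta_j(\tau)}$ and analytic orthonormal eigenvectors \cite[Chapter II]{Kato}. We take $\theta_j(0)=0$. The $\theta_j$ are then strictly increasing, with sum $2\tau\int\Tr W$. For $0<\tau<1$ they meet $2\pi\Z$ at most $\sum_j\theta_j(1)/2\pi$ times in all.
\end{proof}

\subsection{The counting theorem}

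Functions on $\cU$ are extended by zero, and $B$ acts in the variable $y$.

\begin{theorem}\label{count}
Let $\cU\subset\R\times\R^n$ be open, and let $N$ be positive, continuous and integrable on $\cU$. Let $\mathcal V\subset C^1_c(\cU)$ be a finite-dimensional space such that
\begin{equation}\label{negative}
\int_{\cU}\frac{(\pt_xu)^2}{N}<\int_{\cU}N(Bu)^2\qquad\forall\, u\in\mathcal V\setminus\{0\}.
\end{equation}
Then $\dim\mathcal V\leq(2\pi)^{-d}v_dk^d\int_{\cU}N$.
\end{theorem}

\begin{proof}
Let $(\beta_i)$ be the image under $B^{1/2}$ of an orthonormal basis of $L^2(\R^n)$. By Parseval's identity, for every $y$,
\[
\sum_i\beta_i(y)^2=(2\pi)^{-n}\int B(p)\,dp=\pi(2\pi)^{-d}v_dk^d.
\]
For $u\in\mathcal V$ put $F_i(x)=\int u(x,y)\beta_i(y)\,dy$ and $B_mu=\sum_{i\leq m}F_i\beta_i$. Then $B_mu\to Bu$ pointwise and boundedly. Since $\mathcal V$ is finite-dimensional, \eqref{negative} remains true with $B_m$ in place of $B$ for some $m$. In particular, $u\mapsto F=(F_1,\ldots,F_m)$ is injective.

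Choose $[x_0,x_1]$ so that all $u\in\mathcal V$ are supported in $(x_0,x_1)\times\R^n$, and set
\[
W_{ij}(x)=\eta\,\delta_{ij}+\int_{D_x}N\beta_i\beta_j\,dy,
\]
where $\eta>0$ and $D_x$ is the section of $\cU$. Then $\int_{D_x}N(B_mu)^2\leq\langle WF,F\rangle$. For $c\in\R^m$, the Cauchy--Schwarz inequality gives
\[
\langle F',c\rangle^2\leq\langle Wc,c\rangle\int_{D_x}\frac{(\pt_xu)^2}{N},
\]
hence $\langle W^{-1}F',F'\rangle\leq\int_{D_x}(\pt_xu)^2/N$. We apply Lemma \ref{sturm} and let $\eta\to0$.
\end{proof}

\section{A weighted inequality on the ball}\label{ball}

The main result of this section is the following.

\begin{theorem}\label{inequality}
Let $D\subset\R^n$ be an open ball and $N$ an affine function which is positive on $D$. For all $k>0$ and $u\in C^1_c(D)$,
\[
\int_DN\bigl(k^2u^2-|\nabla u|^2\bigr)\leq\int_DN(Bu)^2.
\]
\end{theorem}

We shall deduce it in \S\ref{endproof} from a uniqueness statement, Proposition \ref{unique}.

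\subsection{The system $U=CV$, $V=BU$}

Let $D$ have centre $y_0$ and radius $R$, and identify $\pt D$ with $\Sp$. For $f\in C^\infty(\Sp)$ and $i\geq0$, the \emph{layer} $f\delta^{(i)}$ is the distribution $\varphi\mapsto\int_{\pt D}f\,\pt_r^i\varphi\,dS$. We denote by $\mathcal C(D)$ the space spanned by the layers and by the functions $F\one_D$ with $F\in C^\infty(\overline D)$. Its elements act on $C^\infty(\overline D)$.

\begin{definition}
A \emph{solution} on $D$ is a pair $\sigma=(U,V)\in\mathcal C(D)^2$ such that $U=CV$ and $V=BU$ in the open ball $D$. For $w\in C^\infty(\overline D)$ we write $\sigma[w]=\langle V,w\rangle$.
\end{definition}

The \emph{transform} of a pair $\sigma\in\mathcal C(D)^2$ is the function
\[
\widetilde\sigma(\xi,b)=\langle V+bU,e^{\xi\cdot y}\rangle
\]
on the hyperboloid $b^2=k^2+|\xi|^2$, $\xi\in\R^n$. On the sheet $\pm b>0$ we write
\[
\widetilde\sigma=e^{\xi\cdot y_0+R|b|}\sigma_\pm(\xi).
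\]
Put $\al=-\frac{n-1}2$, $c_R=(2\pi R)^{-\al}$ and $\omega=\xi/|\xi|$. By \S\ref{laplace}, the functions $\sigma_\pm$ have asymptotic expansions in homogeneous terms with degrees in $\al+\Z$, and these expansions can be differentiated. A term $F\one_D$ of $V$ contributes to leading order $c_RF|_{\pt D}(\omega)|\xi|^{\al-1}$, and a term $f\delta^{(i)}$ contributes $c_Rf(\omega)|\xi|^{\al+i}$. For the terms of $U$ these contributions are multiplied by $\pm|\xi|$.

We say that $\sigma$ has \emph{type} $(i,j)$ if $\sigma_+=O(|\xi|^{\al+i})$ and $\sigma_-=O(|\xi|^{\al+j})$. The coefficients of these two powers are functions on $\Sp$, possibly zero. We call them the \emph{upper} and \emph{lower coefficients}. The highest layers of $U$ and $V$ cannot cancel on both sheets. Therefore $\sigma$ has type $(0,0)$ if and only if
\begin{equation}\label{type00}
U=F_0\one_D,\qquad V=F_1\one_D+f\delta^{(0)},
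\end{equation}
and its coefficients are then $c_R(f\pm F_0|_{\pt D})$.

For an affine function $N$ we put $A_N=-\dv N\nabla-k^2N$.

\begin{lemma}\label{boost}
Let $N=y_1$. On compactly supported distributions,
\begin{equation}\label{intertwine}
A_NC=-BN,\qquad CA_N=-NB.
\end{equation}
The map $J(U,V)=(NV,-A_NU)$ takes solutions to solutions, and $\widetilde{J\sigma}=b\,\pt_{\xi_1}\widetilde\sigma$ on each sheet. If $w\in C^\infty(\overline D)$ and $A_Nw=0$, then $(J\sigma)[w]=0$.
\end{lemma}

\begin{proof}
On the Fourier side $N$ is $i\pt_1$, and $A_N$ is $\varphi\mapsto i\pt_1\bigl((|p|^2-k^2)\varphi\bigr)-ip_1\varphi$. Since $(|p|^2-k^2)C=-B$ and $\pt_1B=-p_1C$, we get the first identity. The second is its transpose. For a solution they give, in $D$,
\[
C(-A_NU)=NBU=NV,\qquad B(NV)=-A_NCV=-A_NU.
\]
Next, $-A_Ne^{\xi\cdot y}=(b^2y_1+\xi_1)e^{\xi\cdot y}=b\,\pt_{\xi_1}(be^{\xi\cdot y})$, which gives the formula for $\widetilde{J\sigma}$. Finally, $(J\sigma)[w]=-\langle U,A_Nw\rangle$.
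\end{proof}

\subsection{Solutions in one spherical harmonic}

In this paragraph $y_0=0$, and $Y\neq0$ is a homogeneous harmonic polynomial of degree $l$. A compactly supported distribution belongs to the \emph{sector} of $Y$ if its Fourier transform is $Y$ times a radial function. The projection onto a sector commutes with $B$, with $C$ and with restriction to $D$, and it preserves the form \eqref{type00}.

\begin{proposition}\label{sector}
For $j=0,1$, the sector of $Y$ contains a solution of type $(j,-j)$ with upper coefficient $Y$ and lower coefficient $\eps_j(l)Y$, where $\eps_j(l)\in\R$. Every solution of type $(0,0)$ in this sector is a multiple of the one with $j=0$. Moreover:
\begin{enumerate}
\item $\eps_0(l)>0$ for all $l$;
\item $\eps_1(l)\geq0$, except when $n=2$ and $l=0$;
\item if $n=2$ and $E=e^{-2kR}$, then
\[
\eps_0(0)=E,\qquad \eps_0(1)\geq E,\qquad \eps_1(0)=-\frac{E}{16R^2},\qquad \eps_1(1)\geq\frac{3E}{16R^2}.
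\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\nu=l+\frac n2-1$. We first reduce the system to an equation on an interval, and then distinguish two cases.

\medskip\noindent\emph{Reduction.}
Let $U,V$ be distributions in the sector, supported in $\overline D$. Then $\widetilde\sigma=Y(\xi)g(b)$, where $g$ is a real entire function. Its even part comes from $V$ and its odd part from $U$. By the Paley--Wiener--Schwartz theorem, the functions obtained are exactly
\[
g(b)=\langle Z,e^{(b+k)s}\rangle,
\]
with $Z$ a distribution supported in $[-R,R]$. Pairs in $C_c^\infty(D)^2$ correspond to $Z\in C_c^\infty(-R,R)$. A pair of type $(0,0)$ has $U\in L^2$ and $V\in H^{-1}$, hence $\int_1^\infty|g(it)|^2t^{2\nu-1}dt<\infty$, that is,
\begin{equation}\label{sobolev}
Z\in H^{\nu-1/2}(\R).
\end{equation}
Note also that a pair in the sector which satisfies the system in $D$ belongs to $\mathcal C(D)^2$. Indeed $CV$ and $BU$ are smooth, and a distribution of the sector supported on $\pt D$ is a finite sum of layers.

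Let $(u_1,v_1)\in C^\infty_c(D)^2$ be in the sector, and let $g_1$, $Z_1$ correspond to it. We use Plancherel's formula in polar coordinates, with $|p|^2=k^2-b^2$ for $|p|<k$ and $|p|^2=k^2+t^2$ for $|p|>k$. The number $\langle CV-U,v_1\rangle+\langle BU-V,u_1\rangle$ is then a positive constant times
\begin{multline*}
\int_0^k(gg_1)(-b)\,(k^2-b^2)^\nu db-\int_0^\infty\mathrm{Im}\,(gg_1)(it)\,(k^2+t^2)^\nu dt\\
=\mathrm{Re}\int_{-k}^{i\infty}(gg_1)(b)\,(k+b)^\nu(k-b)^\nu db,
\end{multline*}
with principal branches. Since $gg_1$ decreases rapidly in vertical strips, we may integrate along $b=-k+i\tau$, $\tau\geq0$. Write $\widehat Z(\tau)=\langle Z,e^{i\tau s}\rangle$, and define a distribution $q$ by
\begin{equation}\label{q}
\widehat q(\tau)=i\sgn(\tau)\,(i\tau)^\nu(2k-i\tau)^\nu\widehat Z(\tau).
\end{equation}
The last integral equals $\frac12\int_\R\widehat q\,\widehat Z_1\,d\tau=\pi\langle q,Z_1(-\,\cdot)\rangle$. Hence the system holds in $D$ if and only if $q=0$ on $(-R,R)$.

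\medskip\noindent\emph{The case of odd $n$.}
Here $\nu=m+\frac12$ with $m\geq0$ an integer, and $i\sgn(\tau)(i\tau)^\nu=\pm(-i\tau)^\nu$, the sign depending only on $m$. So $q$ is the convolution of $Z$ with a distribution supported in $[0,\infty)$. Up to sign, the convolution inverse of the latter is $e^{-ks}K$, where
\[
K=f_+*f_-,\qquad f_\pm(s)=\frac{s_+^{\nu-1}e^{\pm ks}}{\Gamma(\nu)}.
\]
The function $K$ is smooth on $[0,\infty)$, and $K(s)\sim s^{2m}/(2m)!$ at $0$. The system says that $q$ is supported in $\{-R\}\cup[R,\infty)$. Equivalently, $\Lambda=e^{ks}Z$ satisfies
\[
\Lambda(s)=\bigl(P(\pt)K\bigr)(s+R)\quad\text{on }(-\infty,R)
\]
for some polynomial $P$.

Let $\Delta_r=\det\bigl(K^{(i+i')}(2R)\bigr)_{0\leq i,i'<r}$ and $\Delta_0=1$. We claim that
\begin{equation}\label{hankel}
(-1)^{r(r-1)/2}\Delta_r>0\qquad\text{for }r\leq m+1.
\end{equation}
This is an instance of total positivity \cite{Karlin}. The derivatives $f_\pm^{(i)}$ with $i\leq m$ are locally integrable, so Andr\'eief's identity gives
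\[
\Delta_r=\int_{0<t_1<\cdots<t_r<2R}\det\bigl(f_+^{(i)}(t_a)\bigr)\det\bigl(f_-^{(i)}(2R-t_a)\bigr)\,dt.
\]
For $i\leq m$, the quotient $f_\pm^{(i)}(t)/f_\pm(t)$ is a polynomial of degree $i$ in $1/t$ with positive leading coefficient. The two determinants are therefore positive multiples of the Vandermonde determinants of the numbers $1/t_a$ and $1/(2R-t_a)$. The first sequence decreases and the second increases, which proves \eqref{hankel}.

Suppose $r=m-j\geq0$. By \eqref{hankel}, the polynomials $P$ of degree at most $r$ for which $\Lambda^{(i)}(R^-)=0$ for all $i<r$ form a line. This line is spanned by a monic polynomial of degree $r$, and for it $\Lambda^{(r)}(R^-)=\Delta_{r+1}/\Delta_r$. Extend this $\Lambda$ by zero. Then $g(b)=\int\Lambda e^{bs}ds$ satisfies
\[
g(b)\sim(-1)^r\frac{\Delta_{r+1}}{\Delta_r}\,\frac{e^{Rb}}{b^{m-j+1}}\quad(b\to+\infty),\qquad
g(b)\sim\frac{e^{R|b|}}{|b|^{m+j+1}}\quad(b\to-\infty).
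\]
Since $l-m-1=\al$, the solution has type $(j,-j)$, and $\eps_j(l)>0$ by \eqref{hankel}. If $m=0$ and $j=1$, we take $\Lambda=\delta_R$, so that $g=e^{Rb}$ and $\eps_1=0$.

Finally, for a solution of type $(0,0)$, \eqref{sobolev} reads $\Lambda\in H^m(\R)$. This forces $\deg P\leq m$ and $\Lambda^{(i)}(R^-)=0$ for $i<m$, which proves uniqueness.

\medskip\noindent\emph{The case of even $n$.}
Here $\nu\geq0$ is an integer. Put $\Theta=(\pt+2k)^\nu Z$, so that
\[
g(b)=(k-b)^{-\nu}\langle\Theta,e^{(b+k)s}\rangle.
\]
A distribution $\Theta$ supported in $[-R,R]$ arises in this way if and only if it annihilates $s^ie^{2ks}$ for all $i<\nu$. By \eqref{q}, the system says that the Hilbert transform of $\Theta$ is a polynomial of degree less than $\nu$ on $(-R,R)$. Let
\[
m_j(s)=(R-s)^{-\frac12-j}(R+s)^{-\frac12+j}\qquad(|s|<R),
\]
where $m_1$ is taken as a Hadamard finite part at $s=R$. By Lemma \ref{hilbert}, $\Theta=Qm_j$ gives a solution when $Q$ is the monic orthogonal polynomial of degree $\nu$ for the weight $\mu_j=e^{2ks}m_j$. By the same lemma and \eqref{sobolev}, every solution of type $(0,0)$ is a multiple of the one with $j=0$.

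Watson's lemma gives
\begin{equation}\label{watson}
(-1)^\nu g(b)\sim
\begin{cases}
Q(R)\,\Gamma(\tfrac12-j)\,(2R)^{j-\frac12}\,e^{kR}\;b^{j-\nu-\frac12}e^{Rb},&b\to+\infty,\\[1mm]
(-1)^\nu Q(-R)\,\Gamma(\tfrac12+j)\,(2R)^{-j-\frac12}\,e^{-kR}\;|b|^{-j-\nu-\frac12}e^{R|b|},&b\to-\infty.
\end{cases}
\end{equation}
Provided that $Q$ exists and $Q(R)\neq0$, we obtain
\[
\eps_j(l)=E\Bigl(-\frac1{16R^2}\Bigr)^j\,\frac{(-1)^\nu Q(-R)}{Q(R)}.
\]
For $\nu=0$ we have $Q=1$, which gives the stated values. For $j=0$ the weight is positive, so the zeros of $Q$ lie in $(-R,R)$ and $\eps_0>0$.

Let $j=1$ and $\nu\geq1$. On polynomials of degree less than $\nu$, consider the quadratic forms defined by the three weights $\mu_1$, $(R-s)\mu_1$ and $(R+s)\mu_1$. The second is positive definite. The first and third are positive definite on the hyperplane of polynomials vanishing at $R$. They are negative on the constant $1$, because
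\[
\int_{-R}^R\varphi(s)(R-s)^{-3/2}ds=-2\int_{-R}^R\varphi'(s)(R-s)^{-1/2}ds
\]
when $\varphi(-R)=0$, and here $\varphi$ is increasing. The three Gram determinants thus have signs $-,+,-$. In particular $Q$ exists. By the determinant formula for orthogonal polynomials \cite[\S2.2]{Szego}, $Q(R)$ and $(-1)^\nu Q(-R)$ are the quotients of the second and of the third determinant by the first. So $Q(R)<0<(-1)^\nu Q(-R)$, and $\eps_1>0$.

It remains to estimate $\eps_j$ for $\nu=1$, where $Q=s-s_j$ with $s_j=\int s\mu_j/\int\mu_j$. Since $0\leq s_0<R$, we have $\eps_0=E\frac{R+s_0}{R-s_0}\geq E$. Next, $(2R-s)m_1$ is the derivative of $(R+s)^{3/2}(R-s)^{-1/2}$, so
\[
\int(2R-s)\mu_1=-2k\int_{-R}^Re^{2ks}(R+s)^{3/2}(R-s)^{-1/2}ds<0.
\]
As $\int\mu_1<0$ and $Q(R)<0$, we get $R<s_1<2R$. Therefore
\[
\eps_1=\frac{E}{16R^2}\,\frac{s_1+R}{s_1-R}\geq\frac{3E}{16R^2}.\qedhere
\]
\end{proof}

\subsection{Two families of solutions}

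Let $d\omega$ be the invariant probability measure on $\Sp$, and $(\cdot,\cdot)$ the scalar product of $L^2(d\omega)$. We denote by $\eps_j$ the symmetric operator which acts as $\eps_j(l)$ on spherical harmonics of degree $l$.

\begin{proposition}\label{families}
\begin{enumerate}
\item A solution of type $(0,-1)$ is zero.
\item For $e\in C^\infty(\Sp)$ there is a unique solution $S_0(e)$ of type $(0,0)$ with lower coefficient $e$, and its upper coefficient is $\eps_0^{-1}e$. There is a unique solution $S_1(e)$ of type $(1,-1)$ with upper coefficient $e$, and its lower coefficient is $\eps_1e$. Both depend smoothly on the ball.
\item For $w\in C^\infty(\overline D)$ we have $S_j(e)[w]=(a_j,e)$, with
\begin{equation}\label{scaling}
a_j=R^{-\al-j}\,\fa_j(kR)\bigl[w(y_0+R\,\cdot)\bigr].
\end{equation}
Here $\fa_j(\kappa)$ is a continuous linear map from the smooth functions on the closed unit ball to $C^\infty(\Sp)$, and it depends smoothly on $\kappa\in[0,\infty)$. The map $\fa_0(0)$ is a non-zero multiple of the restriction to $\Sp$. If $n=2$, then $\fa_0(0)[1]=\sqrt{2\pi}$ and $\fa_1(0)[1]=\sqrt{\pi/8}$.
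\end{enumerate}
\end{proposition}

\begin{proof}
A solution of type $(0,-1)$ has type $(0,0)$ with lower coefficient zero. Since $\eps_0(l)\neq0$, its projections onto all sectors vanish. This proves (1), and the uniqueness in (2).

By translation and scaling we may suppose that $D$ is the unit ball and that $k$ is replaced by $\kappa=kR$. This produces the factor $R^{-\al-j}$ in \eqref{scaling}. We also allow $\kappa=0$. The kernels of $B$ and $C$ are $\kappa^{n\pm1}$ times entire functions of $\kappa y$, so they are smooth in $\kappa\geq0$ and vanish for $\kappa=0$.

We look for $S_j(e)$ in the form
\[
U=F_0\one_D+f_0\delta^{(0)},\qquad V=F_1\one_D+f_1\delta^{(0)}+f_2\delta^{(1)}.
\]
For $j=0$ the conditions on the type and the coefficient are $f_0=f_2=0$ and $f_1=F_0|_{\pt D}+e/c_1$. For $j=1$ they are $f_0=f_2=e/(2c_1)$ and $f_1=F_0|_{\pt D}+L_\kappa e$. Here $L_\kappa$ is a differential operator on $\Sp$, polynomial in $\kappa$, given by the second terms of the expansions in \S\ref{laplace}.

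In both cases the system becomes an equation $F=\mathcal K_\kappa F+\mathcal K_{\kappa,j}e$ for $F=(F_0,F_1)\in C(\overline D)^2$. The operator $\mathcal K_\kappa$ is compact and smoothing, and $\mathcal K_{\kappa,j}$ has a smooth kernel. The operator $1-\mathcal K_\kappa$ is injective, by (1) if $\kappa>0$ and trivially if $\kappa=0$. Hence it is invertible, and $F$ is obtained from $e$ by an integral operator whose kernel is smooth in all variables, including $\kappa$.

This proves existence and smooth dependence, and by transposition the assertions on the maps $\fa_j(\kappa)$ and on $\fa_0(0)$. The remaining coefficient of $S_j(e)$ depends continuously on $e$, and Proposition \ref{sector} identifies it on spherical harmonics.

Finally let $n=2$. By symmetry $\fa_j(\kappa)[1]$ is constant. For the radial solution with $\Theta=m_j$ we have $\langle V,1\rangle=\frac12(g(\kappa)+g(-\kappa))$, which tends to $\int m_j=(-1)^j\pi$ as $\kappa\to0$. By \eqref{watson}, the lower coefficient for $j=0$ tends to $\sqrt{\pi/2}$, and the upper coefficient for $j=1$ tends to $-2\sqrt{2\pi}$. Dividing gives the two values.
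\end{proof}

\subsection{A monotonicity formula along a pencil of balls}

\begin{proposition}\label{unique}
Let $N=y_1$, and let $D$ be a ball with $\overline D\subset\{y_1>0\}$. Let $w\in C^\infty(\overline D)$ satisfy $A_Nw=0$. If $\sigma[w]=0$ for every solution $\sigma$ of type $(0,0)$ on $D$, then $w=0$.
\end{proposition}

\begin{proof}
We may suppose that the centre of $D$ lies on the first coordinate axis $\R\mathbf e_1$. For suitable $h,\rho_1>0$ we then have $D=D_{\rho_1}$, where $D_\rho$ is the ball with centre $z\mathbf e_1$ and radius $R$ given by
\[
z=h\cosh\rho,\qquad R=h\sinh\rho.
\]
Since $z\pm R=he^{\pm\rho}$, these balls increase with $\rho$. On $\pt D_\rho$ the weight is $N=z+R\omega_1$. From now on $S_j$, $\eps_j$ and $a_j$ refer to $D_\rho$, for $0<\rho\leq\rho_1$. The hypothesis says that $a_0=0$ at $\rho_1$.

\medskip\noindent\emph{Step 1: evolution of $a_0$ and $a_1$.}
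Let $\mathcal X$ be the tangential part of $\pt_{\xi_1}$ on $\Sp$, and put
\[
T_\beta=\pt_\rho-\mathcal X-\beta\omega_1.
\]
Thus $(\pt_\rho-|\xi|\pt_{\xi_1})(e|\xi|^\beta)=(T_\beta e)|\xi|^\beta$. Since $\mathcal X\omega_1=1-\omega_1^2$ and $\dv\mathcal X=2\al\omega_1$, we have
\begin{equation}\label{dual}
T_1N=0,\qquad \frac{d}{d\rho}(e,e')=(T_\beta e,e')+(e,T_{2\al-\beta}e').
\end{equation}
The phase $z\xi_1+R|b|$ has the same derivative $z|b|+R\xi_1\sim N|\xi|$ under $\pt_\rho$ and under $|b|\pt_{\xi_1}$. By Lemma \ref{boost}, the operator $\pt_\rho+J$ therefore multiplies the leading term of $\sigma_+$ by $2N|\xi|$, and acts on $\sigma_-$ as $\pt_\rho-|b|\pt_{\xi_1}$. For $\pt_\rho-J$ the two sheets are exchanged.

The derivative in $\rho$ of a smooth family of solutions is a solution, because a compact subset of $D_\rho$ lies in all nearby balls. Hence, for $e$ depending smoothly on $\rho$,
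\begin{align*}
(\pt_\rho+J)S_0(e)&=S_0(T_\al e)+S_1(2N\eps_0^{-1}e),\\
(\pt_\rho-J)S_1(e)&=S_1(T_{\al+1}e)+S_0(2N\eps_1e).
\end{align*}
Indeed, in each line the difference of the two sides is a solution of type $(0,-1)$. These identities are an operator form of one step of Laplace's cascade method \cite{Darboux}.

We apply them to $w$. The terms with $J$ vanish by Lemma \ref{boost}, and \eqref{dual} gives
\begin{equation}\label{evolution}
T_\al a_0=2\eps_0^{-1}(Na_1),\qquad T_{\al-1}a_1=2\eps_1(Na_0).
\end{equation}
Write $\|e\|_*^2=(e,\eps_0^{-1}e)$, which is positive for $e\neq0$. Since $T_\al(Na_1)=NT_{\al-1}a_1$, we obtain
\begin{equation}\label{monotone}
\frac{d}{d\rho}(a_0,Na_1)=2\|Na_1\|_*^2+2\bigl(Na_0,\eps_1(Na_0)\bigr).
\end{equation}

\medskip\noindent\emph{Step 2: $a_1=0$ for all $\rho$, when $n\geq3$.}
Here $\eps_1\geq0$, so both terms on the right of \eqref{monotone} are non-negative. The function $(a_0,Na_1)$ vanishes at $\rho_1$, and by \eqref{scaling} it is $O(R^{n-2})$ as $\rho\to0$. It is therefore constant, and $a_1=0$.

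\medskip\noindent\emph{Step 3: $a_1=0$ for all $\rho$, when $n=2$.}
Now $\eps_1$ has one negative eigenvalue, which we compensate as in the proof of Hardy's inequality. Put
\[
\varphi=(Na_0,1),\qquad \psi=(Na_0,\omega_1),\qquad \chi=\frac{E}{4Rz},\qquad G=(a_0,Na_1)-\chi\varphi^2,
\]
where $E=e^{-2kR}$. Since $\al=-\frac12$, we have $T_\al N=\frac32\omega_1N$. So \eqref{dual} and \eqref{evolution} give
\[
\varphi'=2\bigl(N,\eps_0^{-1}(Na_1)\bigr)+\tfrac32\psi.
\]
The functions $1$ and $\sqrt2\,\omega_1$ are orthonormal. By Proposition \ref{sector},
\[
2\bigl(Na_0,\eps_1(Na_0)\bigr)\geq-\frac{E}{8R^2}\varphi^2+\frac{3E}{4R^2}\psi^2,\qquad 2\|N\|_*^2\leq\frac{2z^2+R^2}{E}.
\]
We also have $\frac{3E}{4R^2}\psi^2-3\chi\varphi\psi\geq-\frac{3R^2}{E}\chi^2\varphi^2$. Inserting all this in \eqref{monotone}, we find
\[
G'\geq2\|Na_1-\chi\varphi N\|_*^2+\Bigl(-\chi'-\frac{E}{8R^2}-\frac{2z^2+4R^2}{E}\chi^2\Bigr)\varphi^2.
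\]
As $R'=z$ and $z'=R$,
\[
-\chi'=E\Bigl(\frac1{4R^2}+\frac1{4z^2}+\frac k{2R}\Bigr),\qquad
\frac{2z^2+4R^2}{E}\chi^2=E\Bigl(\frac1{8R^2}+\frac1{4z^2}\Bigr).
\]
Therefore
\[
G'\geq2\|Na_1-\chi\varphi N\|_*^2+\frac{kE}{2R}\varphi^2.
\]
By Proposition \ref{families}(3), both $(a_0,Na_1)$ and $\chi\varphi^2$ tend to $\frac\pi2h\,w(h\mathbf e_1)^2$ as $\rho\to0$. Thus $G(0^+)=0=G(\rho_1)$. It follows that $G'=0$, then that $\varphi=0$, and finally that $a_1=0$.

\medskip\noindent\emph{Step 4: conclusion.}
By \eqref{evolution}, $T_\al a_0=0$. So $(a_0,a_0)$ is constant by \eqref{dual}, and $a_0=0$ for all $\rho$.

Suppose that $w\neq0$. As $A_N$ is elliptic with analytic coefficients in $D$, the function $w$ is analytic there. Let $P$, of degree $r$, be the first non-zero homogeneous term of its Taylor series at $h\mathbf e_1$. Since $z-h=O(R^2)$, the functions $R^{-r}w(z\mathbf e_1+R\,\cdot)$ tend to $P$ with all derivatives. By \eqref{scaling}, $\fa_0(0)[P]=0$. So $P$ vanishes on $\Sp$, a contradiction.
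\end{proof}

\subsection{Proof of Theorem \ref{inequality}}\label{endproof}

Shrinking $D$ slightly decreases the right-hand side, so we may suppose that $N>0$ on $\overline D$. By continuity we may also suppose that $N$ is not constant. After a rigid motion and division by a constant, $N=y_1$. Put
\[
\mu(k)=\sup_{u\in H^1_0(D)\setminus\{0\}}\frac{\int_DN\bigl(k^2u^2-(Bu)^2\bigr)}{\int_DN|\nabla u|^2}.
\]
The numerator is a compact form on $H^1_0(D)$. It is norm continuous in $k$, and $\mu(k)<1$ for small $k$.

If the theorem were false, we would have $\mu(k)=1$ for some $k>0$, and the supremum would be attained at some $u\neq0$. Extend $u$ by zero and put $v=\one_DBu$. The Euler--Lagrange equation reads
\[
A_Nu+B(Nv)=0\quad\text{in }D.
\]
By elliptic regularity $u\in C^\infty(\overline D)$. Let $w=u-Cv$ on $\overline D$. By \eqref{intertwine}, $A_Nw=0$.

Let $(U,V)$ be a solution of type $(0,0)$, written as in \eqref{type00}. Since $u$ vanishes on $\pt D$,
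\[
\langle V,u\rangle=\int_D(BU)u=\int_DUv=\int_D(CV)v=\langle V,Cv\rangle.
\]
So $\langle V,w\rangle=0$, and Proposition \ref{unique} gives $w=0$.

We now have $u=Cv$ and $v=Bu$ in $D$, so $(u,v)$ is itself a solution. It has the form \eqref{type00} with $f=0$ and $F_0|_{\pt D}=0$, hence it has type $(0,-1)$. By Proposition \ref{families}(1), $u=0$. This contradiction proves the theorem.\qed

\subsection{Application: P\'olya's inequality}\label{application}

\begin{proof}[Proof of Theorem \ref{main}]
Let $j\geq1$ and $k^2>\la_j$. By the min--max principle there is a $j$-dimensional subspace of $C_c^\infty(\Omega)$ on which the form $\int|\nabla u|^2-k^2u^2$ is negative definite. We carry it to $\cU$ by Lemma \ref{coordinates}. For each non-zero $u$ in the resulting space,
\[
\int_{\cU}\frac{(\pt_xu)^2}{N}<\int_{\cU}N\bigl(k^2u^2-|\nabla_yu|^2\bigr)\leq\int_{\cU}N(Bu)^2,
\]
where we applied Theorem \ref{inequality} on each section $D_x$. Since $\int_{\cU}N=|\Omega|$, Theorem \ref{count} gives $j\leq(2\pi)^{-d}v_dk^d|\Omega|$. Letting $k^2$ decrease to $\la_j$, we obtain \eqref{polya}.
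\end{proof}

\begin{corollary}
Let $d\geq3$. For every embedded tube of finite volume, as in Example \ref{tube},
\[
\la_j\geq4\pi^2\Bigl(\frac{j}{v_dv_{d-1}\int_Ir^{d-1}}\Bigr)^{2/d}\qquad\forall\, j\geq1,
\]
whatever the shape of the arc $\gamma$.
\end{corollary}

\section{Appendix}

\subsection{A reminder on Laplace's method}\label{laplace}

For $f\in C^\infty(\Sp)$ and $t\to+\infty$, Laplace's method \cite[Theorem 7.7.5]{Hormander} gives
\[
\int_{\Sp}f(\theta)e^{t\omega\cdot\theta}dS(\theta)\sim(2\pi)^{-\al}e^tt^\al\bigl(f(\omega)+t^{-1}P_1f(\omega)+t^{-2}P_2f(\omega)+\cdots\bigr),
\]
where the $P_i$ are differential operators on $\Sp$. The expansion is uniform in $\omega$. It can be differentiated in $t$, in $\omega$ and in any parameter on which $f$ depends smoothly.

Take $t=r|\xi|$. Differentiating $i$ times in $r$ at $r=R$ gives the expansion for a layer $f\delta^{(i)}$. Integrating over $r<R$ gives the expansion for $F\one_D$. The passage from $e^{R|\xi|}$ to $e^{R|b|}$ introduces the factor
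\[
e^{R(|\xi|-|b|)}=1-\frac{k^2R}{2|\xi|}+\cdots,
\]
which does not change the leading terms.

\subsection{On the Hilbert transform on an interval}

The following facts are classical; compare \cite[\S4.3]{Tricomi}. The weights $m_0,m_1$ are those of the proof of Proposition \ref{sector}, and a polynomial of negative degree is zero.

\begin{lemma}\label{hilbert}
Let $\nu\geq0$ be an integer.
\begin{enumerate}
\item If $\deg Q\leq\nu$ and $j\in\{0,1\}$, the Hilbert transform of $Qm_j$ is a polynomial of degree less than $\nu$ on $(-R,R)$.
\item If $\Theta\in H^{-1/2}(\R)$ is supported in $[-R,R]$ and its Hilbert transform has this property, then $\Theta=Qm_0$ with $\deg Q\leq\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $Q(\zeta)(\zeta-R)^{-\frac12-j}(\zeta+R)^{-\frac12+j}$ is holomorphic off $[-R,R]$ and is $O(|\zeta|^{\nu-1})$ at infinity. By Cauchy's formula it is the sum of a polynomial of degree less than $\nu$ and a non-zero multiple of the Cauchy transform of $Qm_j$. Its two boundary values on $(-R,R)$ are opposite. Adding them gives the assertion.

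(2) Suppose first that the Hilbert transform of $\Theta$ vanishes on $(-R,R)$ and that $\langle\Theta,1\rangle=0$. Then $\Theta=\Psi'$, with $\Psi\in H^{1/2}(\R)$ supported in $[-R,R]$, and $(-\pt^2)^{1/2}\Psi=0$ on $(-R,R)$. By dilation and mollification, $\Psi$ is a limit in $H^{1/2}$ of functions in $C_c^\infty(-R,R)$. Hence $\int|\tau||\widehat\Psi|^2d\tau=0$, and $\Theta=0$.

So $\Theta$ is determined by $\langle\Theta,1\rangle$ and a polynomial of degree less than $\nu$. The space of all such $\Theta$ thus has dimension at most $\nu+1$. It contains the functions $Qm_0$, which lie in $L^{3/2}\subset H^{-1/2}$ and form a space of dimension $\nu+1$.
\end{proof}

\end{document}
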